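\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\p{\partial}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\tr{\mathop{\rm tr}}

\begin{document}

\title{Dispersionless limit of the KP and KdV equations\\ for arbitrary initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The dispersionless limit of the KP-II equation is shown to exist, weakly in $L^2$, for all real square integrable initial data and at all times, before and after wave breaking. The same holds for the KdV equation. The limit is given by an explicit variational principle. For smooth compactly supported data, $\hbar^2\log\tau_\hbar$ converges pointwise to the maximum of a concave functional, and the limit obeys the dispersionless Hirota equation exactly where the solutions converge strongly. The proof rests on a Feynman--Kac formula for the Cauchy problem, which expresses the $\tau$-function as an exponential moment of the initial data along non-intersecting random paths. In particular, $\log\tau_\hbar$ is a convex functional of the initial data.
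\end{abstract}

\section{Introduction}

Dispersionless integrable hierarchies are obtained from soliton hierarchies through the limit
\begin{equation}\label{lim}
F=\lim_{\hbar\to0}\hbar^2\log\tau_\hbar ,
\end{equation}
which formally turns the bilinear Hirota equations into non-linear equations for $F$ \cite{TT}. Extending \cite{WZ}, Zabrodin \cite{Z} constructed a large family of functions $F$ from an electrostatic variational principle and used them to describe conformal maps. His paper leaves two general questions. The existence of the limit (\ref{lim}) enters there as a hypothesis on the solution, and one would like to know when it holds. He also asks whether a given solution of the dispersionless equations has a boundary problem behind it.

We study these questions for the first equation of the KP hierarchy with real times $t_1=x$, $t_2=y$, $t_3=-4t$. For $F_\hbar=\hbar^2\log\tau_\hbar$, this Hirota equation reads
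\begin{equation}\label{Hir}
\p_x\p_tF_\hbar+6(\p_x^2F_\hbar)^2+\hbar^2\p_x^4F_\hbar+3\p_y^2F_\hbar=0 .
\end{equation}
The function $u^\hbar=2\p_x^2F_\hbar$ then solves the KP-II equation
\begin{equation}\label{KP}
u_t+6uu_x+\hbar^2u_{xxx}+3\p_x^{-1}u_{yy}=0 .
\end{equation}
Solutions independent of $y$ are solutions of the KdV equation. At $\hbar=0$ smooth solutions break in finite time. For small $\hbar>0$ rapid oscillations appear instead, and the problem is to find the limit of $u^\hbar$ at all times from its initial data.

For the KdV equation this problem was solved by Lax and Levermore \cite{LL} for data with one positive hump, after replacing them by nearby multisoliton data. Venakides \cite{V} extended their theory to classes of data with non-trivial reflection coefficient and of periodic data. For analytic one-hump data the oscillations themselves are described in \cite{DVZ}. These works depend on WKB asymptotics of the spectral data, and so on the shape of the initial profile. A limit for general data is known for the Benjamin--Ono equation \cite{Ge}. For the KP equation there are modulation theories \cite{Kr,ABW}, numerical results and conjectures \cite{KSM,DGK}, and a formal inverse scattering transform at $\hbar=0$ \cite{MS}. To our knowledge, the existence of the limit after breaking has not been proved for data localized in the plane, nor for general $L^2$ data in the KdV case.

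Below, $L^2$ means the real space $L^2(\R^2)$ for KP and $L^2(\R)$ for KdV, and likewise for other function spaces. Throughout, $0<\hbar\le1$. Let $A_\hbar=-\hbar^2\p_x^3-3\p_x^{-1}\p_y^2$ be the Fourier multiplier with symbol $i(\hbar^2k^3-3l^2/k)$. Equation (\ref{KP}) is understood as
\begin{equation}\label{Duh}
u(t)=e^{tA_\hbar}u(0)-3\int_0^te^{(t-t')A_\hbar}\p_x\big(u(t')^2\big)\,dt' .
\end{equation}
We use the well-posedness theory of Bourgain \cite{B1,B2}, see also \cite{TTz}. For data in $L^2$ it gives a global solution in $C(\R;L^2)$ which conserves the $L^2$ norm and retains $H^k$ regularity. The solution is built by contraction on time intervals depending only on the $L^2$ norm. Hence it is a real-analytic function of the data, with values in $C([0,t_*];L^2)$ for each $t_*$. By the symmetry $(x,t)\to(-x,-t)$ it is enough to consider $t>0$.

To state the results, put
\[
\alpha=\frac1{12t},\qquad \rho_0(r)=\frac1\pi\,(\alpha r)_+^{1/2},
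\]
where $z_\pm=\max(\pm z,0)$. Let $\mathcal T$ be the set of smooth functions $T(r,s)$ on $\R^2$ such that $T_r>0$, and $T(r,s)=r$ outside a compact set. Their action is
\begin{equation}\label{I}
I(T)=\iint\rho_0(r)\Big[\frac{T_s^2}4+\frac{\alpha r}3\Big(\frac1{T_r^2}+2T_r-3\Big)\Big]dr\,ds\ \ge 0 .
\end{equation}
For $V\in L^2$ we define
\begin{equation}\label{W}
W(r,s)=V(x+\alpha s^2+r,\;y+s),
\end{equation}
\begin{equation}\label{G}
G[V](x,y,t)=\sup_{T\in\mathcal T}\Big\{\iint\rho_0(r)\big[W(T(r,s),s)-W(r,s)\big]dr\,ds-I(T)\Big\}.
\end{equation}

\begin{theorem}\label{T1}
Let $u^\hbar$ solve the KP-II or the KdV equation, and let $u^\hbar(0)\to u_0$ in $L^2$ as $\hbar\to0$. Put $G=G[u_0]$.
\begin{itemize}
\item[(A)] For every $t>0$ the function $G(\cdot,t)$ is locally integrable, and $u^\hbar(t)$ converges weakly in $L^2$ to
\begin{equation}\label{main}
u(t)=e^{tA_0}u_0+2\p_x^2G(\cdot,t).
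\end{equation}
In the KdV case $e^{tA_0}u_0=u_0$.
\item[(B)] The functions $(u^\hbar-u)^2$ converge as distributions on $\{t>0\}$ to a measure $\mu\ge0$, and
$G_{xt}+3G_{yy}+\frac32u^2=-\frac32\mu$.
\item[(C)] If equation (\ref{Duh}) with $\hbar=0$ has a solution $v\in C([0,t_*];H^3)$ with $v(0)=u_0$, then $v$ is given by (\ref{main}).
\end{itemize}
\end{theorem}

Thus (\ref{main}) solves the Cauchy problem for the dispersionless KP equation and continues its solutions past the breaking time. Theorem \ref{T1} is deduced from a statement about $\tau$-functions.

\begin{theorem}\label{T2}
Let $u^\hbar(0)=V\in C_c^\infty$, and let $t>0$.
\begin{itemize}
\item[(A)] We have $u^\hbar=2\hbar^2\p_x^2\log\tau_\hbar$, where
\begin{equation}\label{FK}
\tau_\hbar(x,y,t)=\mathbb E\exp\Big(\frac1\hbar\sum_i\int W(X_i(s),s)\,ds\Big).
\end{equation}
Here the $X_i$ are the non-intersecting paths of free fermions filling the negative spectrum of $-\hbar^2\p_r^2-\alpha r$. The expectation is defined precisely in Sec.~3.
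\item[(B)] The limit (\ref{lim}) exists at every point, and
\begin{equation}\label{F}
F(x,y,t)=\sup_{T\in\mathcal T}\Big\{\iint\rho_0(r)\,W(T(r,s),s)\,dr\,ds-I(T)\Big\}.
\end{equation}
\item[(C)] We have $u=2F_{xx}$ and $F_{xt}+6F_{xx}^2+3F_{yy}=-\frac32\mu$. So $F$ obeys the dispersionless Hirota equation on an open set if and only if $u^\hbar\to u$ in $L^2_{\rm loc}$ there.
\end{itemize}
\end{theorem}

Several ingredients come from earlier work. The paths $X_i$ form, up to scaling, the Airy ensemble of Pr\"ahofer and Spohn \cite{PS}. Its multiplicative functionals were written as Fredholm determinants in \cite{BCR}, and Fredholm determinants are classical solutions of the KP equation \cite{PoS}. The closest predecessor of (\ref{FK}) is the theorem of Quastel and Remenik \cite{QR} that distribution functions of the KPZ fixed point solve KP-II; see also \cite{CCR}. Those solutions have singular initial data. The point of (\ref{FK}) is that a regular potential acting on the paths is itself the initial value of the solution. The action (\ref{I}) is an infinite-mass version of the one found for matrix integrals by Matytsin \cite{Ma} and by Guionnet and Zeitouni \cite{GZ}. We do not use their large deviation results.

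Section 2 gives three equivalent forms of the variational principle. In Sec.~3 we construct the $\tau$-function and prove the Hirota equation for it. Its dispersionless limit is found in Sec.~4. In Sec.~5 we identify it with the solution of the Cauchy problem, and in Sec.~6 we pass to $L^2$ data by convexity. An approximation argument is placed in the appendix.

\section{Variational principle for the function $F$}

Let $\mathcal V$ be the space of smooth bounded real functions $V(x,y)$ which vanish for $|x|\ge R$, with some $R=R(V)$. It contains $C_c^\infty$ in both the KP and the KdV case. Fix $V\in\mathcal V$ and a point $(x,y,t)$. The function (\ref{W}) is bounded and vanishes for $r\ge R-x-\alpha s^2$.

Introduce the energy density and its Legendre transform,
\begin{align*}
e(r,\rho)&=\frac{\pi^2}3(\rho^3-\rho_0^3)-\alpha r(\rho-\rho_0),\qquad \rho\ge0,\\
e^*(r,z)&=\max_{\rho\ge0}\big(\rho z-e(r,\rho)\big)=\frac2{3\pi}\big[(\alpha r+z)_+^{3/2}-(\alpha r)_+^{3/2}\big].
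\end{align*}
Note that
\begin{equation}\label{e}
e=\frac{\pi^2}3(\rho-\rho_0)^2(\rho+2\rho_0)\quad(r>0),\qquad
e=\frac{\pi^2}3\rho^3+\alpha|r|\rho\quad(r<0).
\end{equation}
If $w(r,s)$ is bounded and vanishes for $r\ge C-cs^2$, with $c>0$, then
\begin{equation}\label{Young}
\rho|w|\le e(r,\rho)+e^*(r,|w|),
\end{equation}
and the last term is bounded and compactly supported.

Call a pair of locally integrable functions $\rho\ge0$, $j$ on $\R^2$ \emph{admissible} if $\rho_s+j_r=0$ and
\[
\mathcal A(\rho,j)=\iint\Big[e(r,\rho)+\frac{j^2}{4\rho}\Big]dr\,ds<\infty .
\]
It is understood that $j=0$ where $\rho=0$. For such a pair $\rho W$ is integrable, by (\ref{Young}).

\begin{proposition}\label{dual}
The supremum in (\ref{F}) is equal to
\begin{equation}\label{three}
\max_{(\rho,j)\ {\rm admissible}}\Big\{\iint\rho W-\mathcal A(\rho,j)\Big\}
=\inf_{\varphi\in C_c^\infty(\R^2)}\iint e^*(r,W+\varphi_s+\varphi_r^2)\,dr\,ds .
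\end{equation}
\end{proposition}

\begin{proof}
For $T\in\mathcal T$, let $\rho\,dr$ and $j\,dr$ be the images of $\rho_0\,dr$ and $\rho_0T_s\,dr$ under $T(\cdot,s)$. Then $\rho_s+j_r=0$ and
\begin{equation}\label{P}
\int e(r,\rho)\,dr=P(T):=\int\rho_0\Big[\frac{\alpha r}3\Big(\frac1{T_r^2}-1\Big)-\alpha(T-r)\Big]dr .
\end{equation}
Since $\rho_0=\frac23(r\rho_0)'$, integration by parts gives $\mathcal A(\rho,j)=I(T)$. So (\ref{F}) is at most the supremum over admissible pairs. The opposite inequality is proved in the appendix.

Equality (\ref{three}) is a duality of the kind used in optimal transport \cite{BB}. For real $\rho,j$,
\begin{equation}\label{point}
\inf_{a,c\in\R}\big[e^*(r,W+a+c^2)-\rho a-jc\big]=\rho W-e(r,\rho)-\frac{j^2}{4\rho},
\end{equation}
where the right side is $-\infty$ if $\rho<0$, or if $\rho=0\ne j$. Taking $(a,c)=(\varphi_s,\varphi_r)$ and integrating gives ``$\le$'' in (\ref{three}). In particular, the infimum $\gamma$ in (\ref{three}) is finite.

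On $C_c(\R^2;\R^2)$ consider the finite convex functionals
\[
B(a,c)=\iint e^*(r,W+a+c^2),\qquad
\tilde B(a,c)=\inf_\varphi B(a+\varphi_s,c+\varphi_r).
\]
The second is finite because it is convex, never $+\infty$, and finite at $0$. By the Hahn--Banach theorem there is a linear functional $\ell$ with $B\ge\tilde B\ge\gamma+\ell$. It vanishes on the pairs $(\varphi_s,\varphi_r)$, where $\tilde B$ is constant. Among pairs supported in a fixed box, $B$ is bounded above on bounded sets of $L^{3/2}\times L^3$. Hence $\ell(a,c)=\iint(\rho a+jc)$ with $\rho\in L^3_{\rm loc}$, $j\in L^{3/2}_{\rm loc}$ and $\rho_s+j_r=0$.

By density, $B-\ell\ge\gamma$ holds for all bounded measurable $a,c$ supported in a box $D$. Minimize pointwise over $|a|,|c|\le n$ and let $n\to\infty$. By (\ref{point}), $\rho\ge0$ and
\[
\iint_D\Big[\rho W-e-\frac{j^2}{4\rho}\Big]\ge\gamma
\]
for all large $D$. Inequality (\ref{Young}) with $w=2W$ now shows that $\mathcal A(\rho,j)<\infty$. Letting $D$ exhaust the plane finishes the proof.
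\end{proof}

The maximizing pair is unique, because $e$ is strictly convex in $\rho$ and $j^2/\rho$ is strictly convex in $j$. The following remark is not used below. In a region where the maximizer is smooth and $\rho>0$, the Euler--Lagrange equation for $p=j/(2\rho)+i\pi\rho$ is
\[
p_s+(p^2+\alpha r+W)_r=0 .
\]
This is the dispersionless Lax equation, written in a moving frame and with complex momentum. The free boundary problem for the region $\{\rho>0\}$ plays the part that the inverse potential problem plays in \cite{Z}.

\section{Free fermions and the Hirota equation}

Let $H=-\hbar^2\p_r^2-\alpha r$ on $(-\infty,L)$, with the Dirichlet condition at a large $L$. Its spectrum is discrete and simple. Let $E_1<\dots<E_N$ be the negative eigenvalues and $\mathbf E$ their sum. We identify antisymmetric functions of $N$ variables with functions on the chamber
\[
\mathcal C=\{r_1<\dots<r_N<L\}.
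\]
The sum $\mathbf H$ of $N$ copies of $H$ becomes a Dirichlet operator in $\mathcal C$. Its ground state $\Psi$ is the Slater determinant of the first $N$ eigenfunctions. It has no zeros in $\mathcal C$, and we normalize it by $\Psi>0$, $\|\Psi\|=1$.

Let $X(s)=(X_1,\dots,X_N)$ be the stationary diffusion in $\mathcal C$ with generator $\hbar^{-1}\Psi^{-1}(\mathbf E-\mathbf H)\Psi$ and invariant density $\Psi^2$. For $V\in\mathcal V$ put
\begin{equation}\label{tauLS}
\tau_{L,S}[V]=\mathbb E\exp\Big(\frac1\hbar\sum_{i=1}^N\int_{-S}^SW(X_i(s),s)\,ds\Big).
\end{equation}
By the Feynman--Kac formula, $\tau_{L,S}=\langle\Psi,\Theta(S)\rangle$, where
\begin{equation}\label{Theta}
\hbar\,\p_s\Theta=\Big(\sum_iW(r_i,s)-\mathbf H+\mathbf E\Big)\Theta,\qquad\Theta(-S)=\Psi .
\end{equation}
The meaning of (\ref{FK}) is
\begin{equation}\label{deftau}
\tau_\hbar[V]=\lim_{S\to\infty}\lim_{L\to\infty}\tau_{L,S}[V].
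\end{equation}

\begin{proposition}\label{Fred}
For $V\in\mathcal V$, the limit $\tau_\hbar[\eps V]$ exists locally uniformly in $\eps\in\mathbb C$. It is entire in $\eps$, and jointly smooth in $(\eps,x,y,t)$ for $t>0$. Where it does not vanish, $\hbar^2\log\tau_\hbar[\eps V]$ satisfies (\ref{Hir}).
\end{proposition}

\begin{proof}
Rescaling $x,y,t,r,s$ by $\hbar$ reduces the statement to $\hbar=1$. We absorb $\eps$ in $V$; all estimates are locally uniform in $\eps$.

We first define the limiting kernel. Let
\[
\Phi(\xi,s)=\frac1{2\pi i}\int_{\kappa+i\R}e^{4tk^3+sk^2+\xi k}\,dk,\qquad 12t\kappa+s>0 .
\]
Then $\Phi_s=\Phi_{\xi\xi}$ and $\Phi_t=4\Phi_{\xi\xi\xi}$. Choosing $\kappa=1+s_-/(6t)$, we see that $\Phi$ and each of its derivatives are bounded by
\begin{equation}\label{Phib}
C\exp(\xi+|s|-cs_-^3)
\end{equation}
when $\xi$ is bounded above and $t$ stays in a compact subset of $(0,\infty)$. For $q=(\xi,\eta)$ and $a,b\ge0$ set
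\[
\psi^*_a(q)=\Phi(\xi-x-a,\,y-\eta),\qquad\psi_b(q)=\Phi(\xi-x-b,\,\eta-y).
\]
Let $U(q,q')$ be the fundamental solution of $\p_\eta-\p_\xi^2-V(\xi,\eta)$, equal to zero for $\eta<\eta'$. Define
\begin{equation}\label{K}
K(a,b)=\int\psi^*_aV\psi_b\,dq+\iint\psi_a^*(q)V(q)U(q,q')V(q')\psi_b(q')\,dq\,dq' .
\end{equation}
We have $\int|U|\,d\xi'\le e^{\|V\|_\infty(\eta-\eta')}$, and $\max(|\eta|,|\eta'|)=\max(\eta_+,\eta'_-)$ for $\eta'\le\eta$. So the cubic terms in (\ref{Phib}) make the integrals converge absolutely. The kernel $K$ and its derivatives are $O(e^{-a-b})$, locally uniformly in $(x,y,t)$. By Hadamard's inequality, the Fredholm series for $\det(1+K)$ on $L^2(0,\infty)$ converges with all derivatives.

Next we check the Hirota equation. Both $\psi^*_a$ and $\psi_b$ satisfy $\p_t=-4\p_x^3$, while $\p_y\psi^*_a=\p_x^2\psi^*_a$ and $\p_y\psi_b=-\p_x^2\psi_b$. For finite families $\phi_i^*,\phi_j$ of solutions of these linear equations, rapidly decreasing as $x\to+\infty$, the Gram determinant $\det(\delta_{ij}+\int_x^\infty\phi_i^*\phi_j\,dx')$ solves
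\[
(D_xD_t+D_x^4+3D_y^2)\,\tau\cdot\tau=0 ,
\]
see \cite{Na} or \cite[Sec.~3.2]{Hi}. This is the bilinear form of (\ref{Hir}). Now (\ref{K}) is the integral of $\psi_a^*(q)\psi_b(q')$ against a measure independent of $(x,y,t)$. Restrict the measure to a large compact set and replace the integral by a Riemann sum. The determinant becomes a Gram determinant of the above form. By (\ref{Phib}), these approximations converge to $\det(1+K)$ with all derivatives. Hence $\det(1+K)$ solves the bilinear equation.

It remains to identify $\det(1+K)$ with (\ref{deftau}). Put
\[
s=\eta-y,\quad r=\xi-x-\alpha s^2,\quad\vartheta=-\alpha sr-\tfrac13\alpha^2s^3,\quad
g_b(r)=\alpha^{1/3}{\rm Ai}\big(\alpha^{1/3}(b-r)\big).
\]
Shifting $k$ by $-\alpha s$ in the integral for $\Phi$ gives
\[
\psi_b=e^{\vartheta+\alpha bs}g_b(r),\qquad\psi_a^*=e^{-\vartheta-\alpha as}g_a(r).
\]
Also, conjugation by $e^\vartheta$ turns $\p_\eta-\p_\xi^2-V$ into $\p_s+H-W$.

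The eigenfunctions of $H$ are the $g_{b_j}$ with $b_j=L+\alpha^{-1/3}z_j$, where $z_1>z_2>\dots$ are the zeros of ${\rm Ai}$, and $E_j=-\alpha b_j$. Let
\[
\omega_j=\|g_{b_j}\|^{-2}=\alpha^{-1/3}{\rm Ai}'(z_j)^{-2}.
\]
The inner product $\langle\Psi,\Theta(S)\rangle$ of two Slater determinants is the determinant of the one-particle inner products. Applying Duhamel's formula twice to the one-particle propagator, we obtain
\[
\tau_{L,S}=\det\big(\delta_{ij}+\sqrt{\omega_i\omega_j}\,K_{L,S}(b_i,b_j)\big)_{b_i,b_j>0}.
\]
Here $K_{L,S}$ is (\ref{K}) with $V$ restricted to $|s|<S$ and with the Dirichlet condition at $r=L$ imposed on $U$. These kernels are uniformly $O(e^{-a-b})$. By the Feynman--Kac representation of $U$ and dominated convergence, they converge locally uniformly as $L\to\infty$, and the limits converge to $K$ as $S\to\infty$.

The classical asymptotics of Airy functions give $z_j-z_{j+1}\to0$ and ${\rm Ai}'(z_j)^2(z_j-z_{j+1})\to1$. So the measures $\sum_j\omega_j\delta_{b_j}$ have uniformly bounded mass on unit intervals and tend to Lebesgue measure as $L\to\infty$. The Fredholm series therefore converge term by term, with a common summable majorant.
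\end{proof}

\section{Dispersionless limit of the $\tau$-function}

We bound $\tau_{L,S}$ from both sides by one-particle quantities. Their asymptotics require only a local Weyl law.

For a bounded continuous function $w(r)$, let $E_j^w$ and $g_j^w$ be the eigenvalues and normalized real eigenfunctions of $H-w$. Put
\[
\nu_r^w=\hbar\sum_jg_j^w(r)^2\,\delta_{E_j^w},\qquad n^w(r)=\nu_r^w\big((-\infty,0)\big),
\]
and let both vanish for $r\ge L$.

\begin{lemma}\label{Weyl}
For every $\beta>0$,
\begin{equation}\label{Lap}
n^w(r)\le\int e^{-\beta E}d\nu_r^w(E)\le\frac1{\sqrt{4\pi\beta}}\exp\Big(\beta\alpha r+\beta\|w\|_\infty+\frac{\hbar^2\alpha^2\beta^3}{12}\Big).
\end{equation}
If $\alpha$ is fixed, $\hbar\to0$, $L\to\infty$ and $w\to w_0$ uniformly, then for every $r$
\[
n^w(r)\to\frac1\pi\big(\alpha r+w_0(r)\big)_+^{1/2},\qquad
\int_{E<0}(E+\alpha r)\,d\nu_r^0(E)\to\frac{\alpha r}3\rho_0(r).
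\]
\end{lemma}

\begin{proof}
The middle term of (\ref{Lap}) is $\hbar$ times the diagonal of the heat kernel. It equals
\[
(4\pi\beta)^{-1/2}\,\mathbb E\Big[\mathbf 1_{\max Y<L}\,\exp\int_0^\beta\big(\alpha Y+w(Y)\big)\Big],
\]
where $Y$ is a Brownian bridge from $r$ to $r$ with variance parameter $2\hbar^2$. The Gaussian variable $\int_0^\beta Y$ has mean $\beta r$ and variance $\hbar^2\beta^3/6$, which gives (\ref{Lap}).

The same expression tends to $(4\pi\beta)^{-1/2}e^{\beta(\alpha r+w_0(r))}$. This is the Laplace transform of the image of $dp/2\pi$ under $p\mapsto p^2-\alpha r-w_0(r)$. Convergence for all $\beta>0$ implies weak convergence of the finite measures $e^{-E}d\nu_r^w$, and their limit has no atoms. Integrate the bounded functions $e^E\mathbf 1_{E<0}$ and $(E+\alpha r)e^E\mathbf 1_{E<0}$.
\end{proof}

The upper bound uses the method of exponential weights, cf.~\cite{Da}.

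\begin{lemma}\label{up}
Let $\varphi\in C_c^\infty(\R^2)$ be supported in $|s|<S$, and let $w=W+\varphi_s+\varphi_r^2$. Then
\begin{equation}\label{two}
\int_{-S}^S\!\int Wn^0\,dr\,ds\le\hbar^2\log\tau_{L,S}\le\int_0^1\!d\theta\int_{-S}^S\!\int w\,n^{\theta w(\cdot,s)}\,dr\,ds .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality is Jensen's inequality for (\ref{tauLS}). For the second, put $\Xi=\Theta\exp(\hbar^{-1}\sum_i\varphi(r_i,s))$. From (\ref{Theta}) and integration by parts,
\[
\frac\hbar2\frac d{ds}\|\Xi\|^2=\Big\langle\Xi,\Big(\sum_iw(r_i,s)-\mathbf H+\mathbf E\Big)\Xi\Big\rangle
\le\big[\tr(H-w)_--\tr H_-\big]\|\Xi\|^2 .
\]
Here $\tr(\cdot)_-$ is the sum of the absolute values of the negative eigenvalues. The inequality holds because any sum of distinct eigenvalues of $H-w$ is at least $-\tr(H-w)_-$. The function $\theta\mapsto\tr(H-\theta w)_-$ is convex, and its derivative is $\hbar^{-1}\int w\,n^{\theta w}dr$ almost everywhere. Finally, $\|\Xi(-S)\|=1$ and $\tau_{L,S}\le\|\Xi(S)\|$.
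\end{proof}

By (\ref{two}) and (\ref{Lap}), $\tau_\hbar[V]>0$. Write $F_\hbar[V]=\hbar^2\log\tau_\hbar[V]$, and let
\[
F_\hbar^{\rm lin}[V]=\p_\eps F_\hbar[\eps V]\big|_{\eps=0}.
\]
This is the limit of the left side of (\ref{two}), so it is linear in $V$. Now use (\ref{two}) with $\varphi=0$, and (\ref{Lap}) with $\beta/\alpha$ in place of $\beta$. For $t\le t_*$ the densities $n$ are at most $C\sqrt\alpha\,e^{\beta r}$. The integral of this function over $\{r\le R-x-\alpha s^2\}$ does not depend on $\alpha$. We conclude that for every $\beta>0$
\begin{equation}\label{decay}
|F_\hbar[V]|+|F_\hbar^{\rm lin}[V]|\le C(V,\beta,t_*)\,e^{-\beta x},\qquad0<t\le t_*,
\end{equation}
uniformly in $x$, $y$ and $\hbar$.

The lower bound is an entropy inequality in the manner of Donsker and Varadhan \cite{DV}. As a trial state we take the ground state transported by $T$. It is again a Slater determinant, so its energy can be computed.

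\begin{lemma}\label{low}
Let $T\in\mathcal T$. There is $k_T\in C_c^\infty(\R^2)$, depending only on $T$, such that for all large $L$ and $S$
\begin{multline*}
\hbar^2\log\tau_{L,S}\ge\int_{-S}^S\!ds\int\!dr\int_{E<0}\Big[W(T,s)-\frac{T_s^2}4+\alpha(T-r)\\
-\Big(\frac1{T_r^2}-1\Big)(E+\alpha r)+\hbar^2k_T\Big]d\nu_r^0(E).
\end{multline*}
It suffices that the support of $T-r$ lie in $\{r<L,\ |s|<S\}$.
\end{lemma}

\begin{proof}
Apply $T(\cdot,s)$ to each coordinate. This gives a family of diffeomorphisms of $\mathcal C$, with some velocity field $v$. The corresponding unitary change of variables $\Gamma_s$ acts in each variable by $(\Gamma_sg)(T(r,s))=g(r)T_r^{-1/2}$.

Let $\chi\in C_c^\infty(\mathcal C)$ be real with $\|\chi\|=1$, and put $\zeta=\Gamma_s\chi$. The density $\zeta^2$ is transported by $v$. The function $\Theta$ is smooth and positive in $\mathcal C$. With $Z=\nabla\log\Theta$ and $Q=\mathbf E+\sum_i(\alpha r_i+W(r_i,s))$,
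\begin{align*}
\frac d{ds}\int\zeta^2\log\Theta
&=\int\zeta^2\big(\hbar\,{\rm div}Z+\hbar|Z|^2+v\cdot Z+\hbar^{-1}Q\big)\\
&\ge\frac1\hbar\int\Big(Q\zeta^2-\hbar^2|\nabla\zeta|^2-\frac14|v|^2\zeta^2\Big)+\int\zeta\,v\cdot\nabla\zeta .
\end{align*}
We have integrated by parts and completed the square in $Z$. The last term equals
\[
-\frac12\int\zeta^2\,{\rm div}\,v=-\frac12\frac d{ds}\int\chi^2\sum_i\log T_r(r_i,s),
\]
so its integral over $[-S,S]$ is zero. The integral of the left side is $\int\chi^2\log(\Theta(S)/\Psi)$.

Since $W$ is bounded, $\Theta(S)/\Psi$ lies between two positive constants. The operators $\Gamma_s$ are uniformly bounded on the form domain of $\mathbf H$. We may therefore let $\chi\to\Psi$ in the form norm. By Jensen's inequality $\int\Psi^2\log(\Theta(S)/\Psi)\le\log\tau_{L,S}$, so
\[
\hbar\log\tau_{L,S}\ge\int_{-S}^S\Big\langle\Gamma_s\Psi,\Big(\sum_iW(r_i,s)-\frac14|v|^2-\mathbf H+\mathbf E\Big)\Gamma_s\Psi\Big\rangle ds .
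\]
The right side is a sum over the normalized eigenfunctions $g$ of $H$ with $E<0$. For each of them,
\[
\int|(\Gamma_sg)'|^2=\int\frac1{T_r^2}\Big(g'-\frac{T_{rr}}{2T_r}g\Big)^2=\int\Big(\frac{g'^2}{T_r^2}+k_1g^2\Big),
\]
where $k_1\in C_c^\infty$ depends only on $T$. With $k_2=T_r^{-2}-1$, the eigenvalue equation gives
\[
\hbar^2\int k_2\,g'^2=\int\Big(k_2(E+\alpha r)+\frac{\hbar^2}2\p_r^2k_2\Big)g^2 .
\]
Summing over $g$ proves the lemma, with $k_T=-k_1-\frac12\p_r^2k_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(B)]
For each $\hbar$ choose $L,S\ge1/\hbar$ such that $|\log\tau_{L,S}-\log\tau_\hbar|\le1$. Let $\hbar\to0$ in Lemmas \ref{up} and \ref{low}. Lemma \ref{Weyl} gives the pointwise limits of the integrands. By (\ref{Lap}), the integrands are dominated by $Ce^{\alpha r}\mathbf 1_{r\le C-\alpha s^2}$. Using (\ref{P}), we obtain
\[
\iint\rho_0W(T,s)-I(T)\le\liminf_{\hbar\to0}F_\hbar\le\limsup_{\hbar\to0}F_\hbar\le\iint e^*(r,W+\varphi_s+\varphi_r^2)
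\]
for all $T$ and $\varphi$. By Proposition \ref{dual}, the optimal bounds coincide.
\end{proof}

The same passage to the limit on the left side of (\ref{two}) gives
\begin{equation}\label{linlim}
F_\hbar^{\rm lin}[V]\to\iint\rho_0W\,dr\,ds .
\end{equation}

\section{The $\tau$-function and the Cauchy problem}

In this section we prove Theorem \ref{T2}(A). By scaling we may take $\hbar=1$, and we write $\tau=\tau_1$.

The limit $t\to0$ is also a semiclassical one. We claim that for $V\in\mathcal V$
\begin{equation}\label{init}
\lim_{t\to0}\log\tau[V](x,y,t)=\frac12\int_x^\infty(\xi-x)V(\xi,y)\,d\xi .
\end{equation}
For each $t$ choose $L,S\ge1/t$ with $|\log\tau_{L,S}-\log\tau|\le t$. The operator $\alpha^{-1}(H-w)$ has the form considered in Lemma \ref{Weyl}, with $(\alpha^{-1/2},1,w/\alpha)$ in place of $(\hbar,\alpha,w)$. As $\alpha\to\infty$ with $w$ uniformly bounded, it follows that $\alpha^{-1/2}n^w(r)$ tends to $r_+^{1/2}/\pi$ and is at most $Ce^r$. Put $\varphi=0$ and $s=\alpha^{-1/2}\sigma$ in (\ref{two}). Both bounds then tend to
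\[
\frac1\pi\iint V(x+\sigma^2+r,\,y)\,r_+^{1/2}\,dr\,d\sigma .
\]
Since $\int(d-\sigma^2)_+^{1/2}d\sigma=\pi d_+/2$, this proves (\ref{init}).

The convergence (\ref{init}) is too weak for a direct appeal to uniqueness for (\ref{KP}). We compare Taylor coefficients in the amplitude of the data instead. This needs uniqueness only for a linear equation.

Let $V\in C_c^\infty$ and $\log\tau[\eps V]=\sum_{n\ge1}\eps^nf_n$. By Proposition \ref{Fred}, the $f_n$ are smooth for $t>0$ and satisfy
\begin{equation}\label{rec}
(\p_x\p_t+\p_x^4+3\p_y^2)f_n=-6\sum_{i=1}^{n-1}\p_x^2f_i\,\p_x^2f_{n-i}.
\end{equation}
To estimate them, take $V^\sharp\in\mathcal V$ with $V^\sharp\ge|V|$, and set $M=\log\tau[V^\sharp]\ge0$, $\delta=1/(1+4M)$. For complex $|\eps|\le\delta$, formula (\ref{tauLS}) and Jensen's inequality give
\[
|\tau[\eps V]-1|\le\tau[\delta V^\sharp]-1\le e^{\delta M}-1 .
\]
Since $\delta M\le1/4$, we get $|\log\tau[\eps V]|\le2\delta M$ on this disk. Cauchy's estimate and (\ref{decay}), used with $\beta=1$ and $\beta=1/n$, yield
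\begin{equation}\label{fn}
|f_n|\le2M(1+4M)^{n-1}\le C_ne^{-x},\qquad0<t\le t_* .
\end{equation}
For fixed $(x,y)$, the functions $\tau[\eps V]$ are bounded on $|\eps|\le1$ uniformly in $t\le t_*$. By (\ref{init}) and Vitali's theorem, as $t\to0$ the coefficient $f_1$ tends pointwise to the right side of (\ref{init}), and $f_n\to0$ for $n\ge2$.

Now let $u[\eps]$ be the solution of (\ref{Duh}) with data $\eps V$, and let $u_n$ be its Taylor coefficients at $\eps=0$. Then
\[
u_1=e^{tA_1}V,\qquad u_n=-3\int_0^te^{(t-t')A_1}\p_x\sum_{i=1}^{n-1}u_iu_{n-i}\,dt'\quad(n\ge2).
\]
Let $\mathcal B$ be the algebra of functions $g$ such that $g$ and $e^xg$ belong to $H^k$ for all $k$. For $t\ge0$ the multiplier $\exp\big(it(k^3-3l^2/k)\big)$ is analytic in the strip $0<{\rm Im}\,k<1$, and its modulus there is at most $e^t$. By the Paley--Wiener theorem, $e^{tA_1}$ is a continuous semigroup on $\mathcal B$, and it acts on $e^xg$ by the multiplier evaluated at $k+i$. By induction, $u_n\in C([0,t_*];\mathcal B)$.

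On functions with $e^xg\in H^k$, the operator $\p_x$ has the bounded inverse $-\int_x^\infty$. It follows that the functions
\[
\tilde f_n=\frac12\int_x^\infty(\xi-x)\,u_n(\xi,y,t)\,d\xi
\]
satisfy (\ref{rec}), are $O(e^{-x})$, and have the same limits at $t=0$ as the $f_n$.

Suppose $f_i=\tilde f_i$ for $i<n$. Then $g=e^x(f_n-\tilde f_n)$ is bounded, tends to zero pointwise as $t\to0$, and solves
\[
(\p_x-1)g_t+(\p_x-1)^4g+3g_{yy}=0 .
\]
The symbol $ik-1$ has no real zeros. So the Fourier transform of $g$ in $(x,y)$ obeys $\hat g_t=\lambda(k,l)\hat g$ with a smooth function $\lambda$. The distribution $e^{-t\lambda}\hat g$ is independent of $t$ and tends to zero as $t\to0$. Hence $g=0$, and $f_n=\tilde f_n$ for all $n$.

Finally, fix $t>0$ and pair $u[\eps]-2\p_x^2\log\tau[\eps V]$ with a test function. The result is real-analytic in $\eps\in\R$, because the flow is real-analytic and $\tau[\eps V]$ is entire in $\eps$ and positive for real $\eps$. Its Taylor series at zero vanishes, so it vanishes at $\eps=1$. This proves Theorem \ref{T2}(A).

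\section{Convexity and square integrable data}

For $V\in C_c^\infty$ put $G_\hbar[V]=F_\hbar[V]-F_\hbar^{\rm lin}[V]$. By H\"older's inequality in (\ref{tauLS}) and by (\ref{two}), at every point $(x,y,t)$ this is a \emph{convex and non-negative} functional of $V$. The results of Sec.~5 and equation (\ref{Hir}) give
\begin{equation}\label{uG}
u^\hbar=e^{tA_\hbar}V+2\p_x^2G_\hbar,\qquad
(\p_x\p_t+\hbar^2\p_x^4+3\p_y^2)G_\hbar=-\frac32(u^\hbar)^2 ,
\end{equation}
and $G_\hbar\to0$ pointwise as $t\to0$.

In the KP case let $m=\big(1+\exp(\sqrt{1+y^2}-x)\big)^{-1}$. In the KdV case let $m=(1+e^{-x})^{-1}$ and integrate in $x$ only. In both cases
\[
0<m<1,\qquad m_x>0,\qquad|m_{xxxx}|+3|m_{yy}|\le Cm_x .
\]
Write $\|f\|_*=\int|f|\,m_x$. All derivatives of $m$ are $O(m)$. By (\ref{decay}) with $\beta=1/2$ and $\beta=2$, the product $G_\hbar m$ has an integrable majorant independent of $t\le t_*$. We may therefore test the second equation in (\ref{uG}) against $m$. Since $G_\hbar\ge0$ and the $L^2$ norm is conserved,
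\[
\frac d{dt}\|G_\hbar\|_*=\int G_\hbar\,(\hbar^2m_{xxxx}+3m_{yy})+\frac32\int(u^\hbar)^2m\le C\|G_\hbar\|_*+\frac32\|V\|_{L^2}^2 .
\]
Hence
\begin{equation}\label{quad}
\|G_\hbar[V]\|_*\le\frac32\,te^{Ct}\,\|V\|_{L^2}^2
\end{equation}
with an absolute constant $C$.

Convexity turns this bound into a stability estimate. If $0<d=\|V'-V\|_{L^2}\le1$, then pointwise
\[
G_\hbar[V']\le G_\hbar[V]+d\,G_\hbar\big[V+(V'-V)/d\big],
\]
and the same holds with $V$ and $V'$ interchanged. Together with (\ref{quad}), this gives
\begin{equation}\label{Lip}
\|G_\hbar[V']-G_\hbar[V]\|_*\le C(t_*)\big(1+\|V\|_{L^2}+\|V'\|_{L^2}\big)^2\|V'-V\|_{L^2}
\end{equation}
for $t\le t_*$. For $d>1$ this follows from (\ref{quad}) alone. The constant does not depend on $\hbar$. So $G_\hbar$ extends by continuity to all $V\in L^2$. Relations (\ref{uG})--(\ref{Lip}) remain valid, because for fixed $\hbar$ the flow is continuous on $L^2$.

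\begin{proof}[Proof of Theorem \ref{T1}]
For $V\in C_c^\infty$, Theorem \ref{T2}(B) and (\ref{linlim}) show that $G_\hbar[V]\to G[V]$ pointwise. By (\ref{decay}) the convergence holds also in $\|\cdot\|_*$. Hence $G[V]$ satisfies (\ref{quad}) for these $V$.

For fixed $T$, the double integral in (\ref{G}) is the convolution of $V$ with a bounded compactly supported function. So $G[V]$ is convex in $V\in L^2$ and lower semicontinuous in both $V$ and $(x,y)$. It is non-negative, as the choice $T=r$ shows. By Fatou's lemma, $G$ satisfies (\ref{quad}) on all of $L^2$. The convexity argument then gives (\ref{Lip}) for $G$ as well.

For $V\in C_c^\infty$ with $\|V-u_0\|_{L^2}\le1$ we now have
\[
\|G_\hbar[u^\hbar(0)]-G[u_0]\|_*\le\|G_\hbar[V]-G[V]\|_*+C\big(\|u^\hbar(0)-V\|_{L^2}+\|u_0-V\|_{L^2}\big).
\]
Letting $\hbar\to0$ and then $V\to u_0$, we see that the left side tends to zero. Also, $e^{tA_\hbar}u^\hbar(0)\to e^{tA_0}u_0$ in $L^2$. By (\ref{uG}), $u^\hbar(t)$ converges to (\ref{main}) as a distribution. It is bounded in $L^2$, so it converges weakly. This proves (A).

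By (\ref{quad}) and dominated convergence in $t$, we have $G_\hbar[u^\hbar(0)]\to G[u_0]$ in $L^1_{\rm loc}$ of space-time. The second equation in (\ref{uG}) shows that $(u^\hbar)^2\to-\frac23(G_{xt}+3G_{yy})$ as distributions. By (A), $uu^\hbar\to u^2$ as distributions. Expanding $(u^\hbar-u)^2$ proves (B).

For (C) we may take $u^\hbar(0)=u_0$, since the limit depends only on $u_0$. Then $u^\hbar$ is continuous in $H^3$. The group $e^{tA_\hbar}$ is unitary, so the usual energy estimate gives
\[
\frac d{dt}\|u^\hbar-v\|_{L^2}^2\le6\|v_x\|_\infty\|u^\hbar-v\|_{L^2}^2+2\hbar^2\|v_{xxx}\|_{L^2}\|u^\hbar-v\|_{L^2}.
\]
Thus $u^\hbar-v=O(\hbar^2)$ in $L^2$ on $[0,t_*]$, and $v=u$.
\end{proof}

To obtain Theorem \ref{T2}(C), note that $F_\hbar\to F$ in $L^1_{\rm loc}$ by (\ref{decay}). Pass to the limit in $u^\hbar=2\p_x^2F_\hbar$ and in (\ref{Hir}), where the non-linear term $\frac32(u^\hbar)^2$ tends to $\frac32(u^2+\mu)$.

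\section{Conclusion}

For the KP-II and KdV equations, the existence of the dispersionless limit needs no assumption on the shape of the initial data. The logarithm of the $\tau$-function is the free energy of non-intersecting paths, with the initial data as the external field. Its limit is the value of a concave variational problem which makes sense at all times. Convexity in the external field gives the stability estimate (\ref{Lip}), uniform in $\hbar$, and this replaces the asymptotic analysis of scattering data.

We have found the weak limits of $u^\hbar$ and $(u^\hbar)^2$, but not the oscillations themselves. It is natural to expect that these are modulated finite-gap solutions whose spectral curve is the double of the region $\{\rho>0\}$ of Sec.~2. This remains open. The argument also does not cover the KP-I equation, for which the paths carry no positive measure.

\section*{Appendix}

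Here we complete the proof of Proposition \ref{dual}. Given an admissible pair $(\rho,j)$, we construct $T\in\mathcal T$ for which the functional in (\ref{F}) is at least $\iint\rho W-\mathcal A(\rho,j)$ minus an arbitrarily small error.

\medskip\noindent\emph{Step 1: smoothing in $s$.}
Replace $(\rho,j)$ by $(1-\eps)(\rho,j)+\eps(\rho_0,0)$ and mollify in $s$. By convexity $\mathcal A$ does not increase. The change in $\iint\rho W$ is small: move the mollifier onto $W$ and use dominated convergence, with (\ref{Young}). So we may assume that $\rho\ge\eps\rho_0$ and that
\[
\mathcal E(s)=\int e(r,\rho(r,s))\,dr
\]
is bounded as well as integrable.

By (\ref{e}) and H\"older's inequality,
$\int_{-\infty}^0\rho\,dr\le C(a^{2/3}\mathcal E^{1/3}+\mathcal E/a)$ for all $a>0$. The choice $a=\mathcal E^{2/5}$ bounds this mass by $C\mathcal E^{3/5}\le C'\mathcal E^{1/2}$. Put
\[
h(r,s)=\int_{-\infty}^r(\rho-\rho_0)\,dr' .
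\]
By the Cauchy--Schwarz inequality, $j$ is integrable on the sets $\{r<C,\ |s|<C\}$. So there is no flux at $r=-\infty$, and $h_s=-j$. For $r>0$ the density $e$ is comparable to $\rho_0h_r^2+|h_r|^3$. Another use of the Cauchy--Schwarz inequality gives
\begin{equation}\label{h}
|h(r,s)|\le C\mathcal E(s)^{1/2}r^{1/4}\quad(r\ge1),\qquad h(r,s)=o(r^{1/4})\quad(r\to\infty,\ s\text{ fixed}).
\end{equation}

\medskip\noindent\emph{Step 2: cutoff at large $r$.}
Let $\chi(r)=\chi_1(r/\Lambda)$, where $\chi_1$ is smooth, $0\le\chi_1\le1$, $\chi_1=1$ on $(-\infty,\frac12]$ and $\chi_1=0$ on $[1,\infty)$. Set
\[
\tilde\rho=\rho_0+(\chi h)_r=\chi\rho+(1-\chi)\rho_0+\chi'h,\qquad\tilde\jmath=\chi j .
\]
This pair satisfies the continuity equation. Let $\Lambda$ be large. On the strip $\Lambda/2<r<\Lambda$ we have $|\chi'h|\le\eps\rho_0/2$, by (\ref{h}). Therefore $\tilde\rho\ge\chi\rho/2$ there, and
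\[
\frac{\tilde\jmath^{\,2}}{\tilde\rho}\le\frac{2j^2}\rho,\qquad e(r,\tilde\rho)\le Ce(r,\rho)+C\rho_0(\chi'h)^2 .
\]
By (\ref{h}), the integral $\int\rho_0(\chi'h)^2dr$ is at most $C\mathcal E(s)$ and tends to zero for each $s$ as $\Lambda\to\infty$. So the action of the strip tends to zero. The term with $W$ is unchanged for large $\Lambda$.

We may thus assume that $h=j=0$ for $r\ge\Lambda$. Then $\rho(\cdot,s)$ and $\rho_0$ have the same finite mass on $(-\infty,\Lambda)$.

\medskip\noindent\emph{Step 3: passage to maps.}
Let $T(\cdot,s)$ be the non-decreasing map of $(0,\Lambda)$ which carries $\rho_0\,dr$ to $\rho\,dr$ on $(-\infty,\Lambda)$. Put $T=r$ for $r\ge\Lambda$. We have $\rho(T)T_r=\rho_0$ almost everywhere, $T_r$ being the pointwise derivative. Hence $\mathcal E(s)=P(T)$, with $P$ as in (\ref{P}).

Let $M>\Lambda$. The images of $\rho\,\mathbf 1_{r<\Lambda}dr$ under $r\mapsto\max(r,-M)$ have a fixed compact support and satisfy the continuity equation with current $j\mathbf 1_{r>-M}$. By the Benamou--Brenier inequality \cite[Theorem 8.3.1]{AGS}, they form an absolutely continuous curve in the quadratic Wasserstein metric, with squared speed at most $\int j^2/\rho\,dr$. On the line, this metric is the $L^2(\rho_0\,dr)$ distance between the monotone maps, which here are $\max(T,-M)$. Consequently $T^M=\max(T,r-M)$ satisfies
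\[
\iint\rho_0\,(T^M_s)^2\le\iint\frac{j^2}\rho .
\]
By (\ref{e}), the set $\{r:T^M\ne T\}$ has $\rho_0$-mass at most $\mathcal E(s)/(\alpha(M-\Lambda))$. On this set $T^M>T$ and $T^M_r=1$ almost everywhere. So replacing $T$ by $T^M$ increases $\int P\,ds$ by at most $O(1/M)$, and it changes $\iint\rho_0W(T,s)$ by $O(1/M)$. We may now assume that $T-r$ is bounded.

\medskip\noindent\emph{Step 4: cutoff in $s$.}
Replace $T-r$ by $\chi_2(s/S)(T-r)$, where $\chi_2\in C_c^\infty(-1,1)$, $0\le\chi_2\le1$, and $\chi_2=1$ near $0$. The norm of $T_s$ in $L^2(\rho_0\,dr\,ds)$ increases by at most $O(S^{-1/2})$. The functional $P$ is convex and vanishes at the identity, so the upper bound for $\int P\,ds$ from Step 3 is preserved. The term with $W$ is unchanged for large $S$, because $T\ge-M$ and $W$ vanishes for $r\ge R-x-\alpha s^2$.

\medskip\noindent\emph{Step 5: smoothing.}
Now $D=T-r$ is bounded and supported in $[0,\Lambda]\times[-S,S]$. Let $k_\eps$ be a smooth probability density supported in $(\eps,2\eps)\times(-\eps,\eps)$. For $r>-\eps$ put
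\[
D^\eps(r,s)=\iint k_\eps(r',s')\,D(r+r',s+s')\,dr'ds',\qquad T^\eps=r+D^\eps .
\]
The function $T^\eps$ is smooth. Since $T$ is monotone, $T_r^\eps$ is at least the corresponding average of $T_r$, and so it is positive.

The weights $\rho_0$ and $r\rho_0$ increase with $r$, and only shifts with $r'>0$ occur. Jensen's inequality therefore bounds the upper limits of $\iint\rho_0(T_s^\eps)^2$ and $\iint r\rho_0(T_r^\eps)^{-2}$ as $\eps\to0$ by the same integrals for $T$. All these integrals are taken over $[0,\Lambda]\times[-S-1,S+1]$. The remaining terms converge, because $T^\eps\to T$ boundedly and in measure on this box.

It remains to extend $T^\eps$ to $r<0$, where $\rho_0=0$. Take a smooth function $b(r)>-\eps/2$ with $0\le b'\le1$ and $b(r)=r$ for $r\ge0$. The $r$-derivative of $r+D^\eps(b(r),s)$ has a positive lower bound. Multiply $D^\eps(b(r),s)$ by a cutoff equal to $1$ for $r\ge0$ and to $0$ near $-\infty$, varying slowly enough to keep this derivative positive. The result is the required element of $\mathcal T$.

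\end{document}
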